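\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Dqc}{\mathrm{D}_{\mathrm{qc}}}
\newcommand{\Knum}{\mathrm{K}_{\mathrm{num}}}
\newcommand{\tor}{\mathrm{tor}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
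\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\title{Stability conditions on projective manifolds of small curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $-\int_X e^{-B-\ii\omega}\ch$ is the central charge of a
Bridgeland stability condition on a complex projective manifold $X$ as soon as
the curvature of $X$, measured against the ample class $\omega$, is below an
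explicit constant depending only on the dimension. In particular, a single
volume threshold works for all projective manifolds near a given compact
K\"ahler manifold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety, and let
$B,\omega\in\NS(X)_\R$ with $\omega$ ample. In string theory, the expression
\[
Z_{B,\omega}(E)\coloneqq-\int_X e^{-B-\ii\omega}\ch(E)
\]
is the leading approximation to the central charge of a brane. It is expected
to be accurate when the curvature of $X$ is small at the string scale
\cite{Dou02,Asp04}. The mathematical counterpart is the conjecture that
$Z_{B,\omega}$ is the central charge of a stability condition on $\Db(X)$ in
the sense of Bridgeland \cite{Bri07}; see \cite[Conjecture 2.1.2]{BMT14}. This
holds for every $\omega$ on surfaces \cite{Bri08,AB13} and on abelian
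threefolds \cite{MP16,BMS16}, but the inequality proposed to prove it on all
threefolds is false \cite{Sch17}. One is thus led to ask how large $\omega$ has
to be. The physical picture suggests that the answer is local: a bound on the
curvature should suffice.

There has been rapid progress on existence. Li \cite{Li26} constructed
stability conditions on every smooth projective variety by restriction from a
projective space. Their central charges involve the Todd class of the normal
bundle, and the required volume is bounded in terms of the Hilbert polynomial
of the embedding \cite{LLL26}. They have the support property on the full
numerical Grothendieck group \cite{Che26}; see also \cite{GRRZ26}. The exact
charge $Z_{B,\omega}$ at large volume is treated in \cite{OAI26} for threefolds
with trivial canonical bundle. Closest to our methods is \cite{LLPZ26}, where
the Frobenius morphism is used to bound $\ch_3$ of tilt-semistable objects,
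with a constant depending on the polarized variety.

A bound coming from a projective embedding can be arbitrarily far from one
coming from curvature. For example, a non-projective hyperk\"ahler manifold is
a limit of projective ones. These have uniformly bounded geometry, while their
ample line bundles leave every bounded subset of the second cohomology. In this
paper we prove that curvature alone suffices, in every dimension.

\subsection{Main results}

For a vector bundle $V$ on $X$ and $\xi\in\NS(X)_\R$, we say that
$V\langle\xi\rangle$ is nef (or ample) if the class $\cO(1)+\xi$ is nef (or
ample) on the bundle of rank one quotients of $V$.

\begin{theo}\label{thm:main}
Let $X$ be a smooth complex projective variety of dimension $n\geq1$, and let
$\omega\in\NS(X)_\R$ be an ample class such that
\begin{equation}\label{eq:hyp}
T_X\Big\langle\frac{\omega}{8n^4}\Big\rangle
\qquad\text{and}\qquad
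K_X+\frac{\omega}{8n^4}
\qquad\text{are nef.}
\end{equation}
Then for every $B\in\NS(X)_\R$ there is a stability condition $\sigma$ on
$\Db(X)$ with central charge $Z_{B,\omega}$ and the following properties.
\begin{enumerate}
\item\label{main:support} It satisfies the support property with respect to
the full numerical Grothendieck group $\Knum(X)$.
\item\label{main:points} Skyscraper sheaves of closed points are
$\sigma$-stable of phase $1$.
\item\label{main:ineq} Let $r$ be the dimension of the smallest rational
subspace of $\NS(X)_\R$ containing $B$ and $\omega$. For every
$\sigma$-semistable object $E$ and every $\ell\geq1$,
\[
\Big|\int_X\omega^\ell e^{-B-\ii\omega}\ch(E)\Big|
\leq 2(2nr)^{2\ell}\,|Z_{B,\omega}(E)|.
\]
\end{enumerate}
\end{theo}

If $B$ and $\omega$ are rational, then $r\leq2$. In this case
\eqref{main:ineq} is a Bogomolov--Gieseker type statement in all degrees: each
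of the numbers $|\int_X\omega^\ell e^{-B}\ch(E)|$ is at most
$|Z_{B,\omega}(E)|$ times a constant depending only on $n$. Note also that the
second condition in \eqref{eq:hyp} is automatic when $K_X$ is nef.

We say that a K\"ahler form $\kappa$, with Chern curvature $\Theta$, has
\emph{curvature at most $c$} if
\[
-c\,\kappa\leq\Big\langle\frac{\ii}{2\pi}\Theta\,w,w\Big\rangle\leq c\,\kappa
\]
as $(1,1)$-forms, for every unit tangent vector $w$. This is a two-sided bound
on the holomorphic bisectional curvature.

\begin{coro}\label{cor:curvature}
The conclusions of Theorem~\ref{thm:main} hold in each of the following cases:
\begin{enumerate}
\item $\omega$ is the class of a K\"ahler form of curvature at most
$1/(8n^5)$;
\item $\omega-8n^4(K_X+(2n+2)H)$ is nef for some very ample divisor $H$.
\end{enumerate}
\end{coro}

The first case includes every ample class on an abelian variety. It also gives
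the following uniformity, which applies to the unbounded collections of
hyperk\"ahler varieties mentioned above.

\begin{coro}\label{cor:families}
Let $(X_s)_{s\in S}$ be a smooth family of compact complex manifolds, let
$0\in S$, and let $\omega_0$ be a K\"ahler class on $X_0$. There are
neighborhoods $S'$ of $0$ and $U$ of $\omega_0$ in $H^2(X_0,\R)$, and a number
$t_0$, with the following property. If $s\in S'$, the fiber $X_s$ is
projective, $\omega\in U\cap\NS(X_s)_\R$, and $t\geq t_0$, then the conclusions
of Theorem~\ref{thm:main} hold for $(X_s,t\omega)$.
\end{coro}

We have not optimized the constant $8n^4$. We do not construct stability
conditions on the non-projective fibers in Corollary~\ref{cor:families}, and we
do not compare ours with the distinguished component of \cite{LLL26}.

\subsection{Outline of the proofs}

In characteristic $p$, the Frobenius morphism $F$ satisfies
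\[
Z_{pB,p\omega}(F^*E)=p^nZ_{B,\omega}(E),
\]
so it turns a fixed volume into a large one. We reduce $X$ modulo a large
prime, and compose $F^*$ with a finite correspondence to a power $A$ of an
elliptic curve. Stability conditions on $A$ are available from
\cite{Liu21,LMPSZ25}; passing from $A$ to projective space is the starting
point of \cite{Li26}.

The resulting functor $\Phi$ need not preserve semistability. In
Section~\ref{sec:prelim} we show that it still induces a stability condition,
provided that its composition $\Phi\Phi^L$ with the left adjoint lowers phases
by at most $1/8$. We also show there that stability conditions lift to
characteristic zero.

It remains to estimate $\Phi\Phi^L$. Up to terms of order $1/p$, this functor
is filtered by tensor products with truncated symmetric powers of $T_X$, of
degree up to $n(p-1)$. Section~\ref{sec:elliptic} bounds the effect of a line
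bundle on phases, independently of $p$. Section~\ref{sec:vanishing} is where
\eqref{eq:hyp} enters: using Steinberg modules, we prove that these truncated
powers have no higher cohomology after a twist which is a small fraction of
$p\omega$. The two estimates are combined in Section~\ref{sec:frobenius}.

\subsection{Conventions}

We write $\Db(X)\subset\Dqc(X)$ for the bounded derived category of coherent
sheaves and the unbounded derived category of quasi-coherent sheaves. Functors
between them are derived, and inverse limits are formed in the stable
$\infty$-category $\Dqc(X)$. A t-structure is written as a pair consisting of
an aisle and its right orthogonal. The upper half plane is denoted by $\HH$.

\section{Inducing and lifting stability conditions}\label{sec:prelim}

After fixing notation in Section~\ref{subsec:basics}, we give two ways of
transporting a stability condition: along a functor which nearly preserves
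phases (Section~\ref{subsec:inducing}), and from the special to the generic
fiber of a family (Section~\ref{subsec:lifting}).

\subsection{Stability conditions}\label{subsec:basics}

Let $\cD$ be a triangulated category and $v\colon\mathrm K_0(\cD)\to\Lambda$ a
homomorphism to a lattice of finite rank, equipped with a norm. A
\emph{stability condition} $\sigma=(Z,\cP)$ with respect to $(\Lambda,v)$
consists of a homomorphism $Z\colon\Lambda\to\C$ and a slicing $\cP$ such that
$Z(v(E))\in\R_{>0}\,e^{\ii\pi\phi}$ for $0\neq E\in\cP(\phi)$. We always
require the \emph{support property}: there is a constant $c$ with
$\|v(E)\|\leq c\,|Z(v(E))|$ for all semistable $E$. We abbreviate $Z(v(E))$ to
$Z(E)$. The \emph{phases} of an object are those of its Harder--Narasimhan
factors, and $\phi^\pm_\sigma$ denote the extreme ones. We call $\sigma$
\emph{rational} if $Z(\Lambda)\subset\Q[\ii]$, and we call $\theta\in\R$ a
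\emph{rational direction} if $e^{\ii\pi\theta}\in\R\cdot\Q[\ii]$.

The distance $\dist(\cP_1,\cP_2)$ is the infimum of the $\epsilon$ such that
$\cP_1(\phi)\subset\cP_2([\phi-\epsilon,\phi+\epsilon])$ for all $\phi$. We use
the following standard facts.
\begin{enumerate}
\item[(S1)] If $\sigma$ is rational and $\theta$ is a rational direction, then
$\cP((\theta,\theta+1])$ is noetherian \cite[Proposition 5.0.1]{AP06}.
Conversely, a stability function $\Lambda\to\Q[\ii]$ on a noetherian heart has
the Harder--Narasimhan property \cite[Proposition B.2]{BM11}.
\item[(S2)] Two stability conditions with equal central charges and with
slicings at distance less than $1$ are equal \cite[Lemma 6.4]{Bri07}.
\item[(S3)] Let $0<\epsilon<1/8$. If the supremum of $|Z'(E)/Z(E)-1|$ over
$\sigma$-semistable $E$ is less than $\sin(\pi\epsilon)$, then $Z'$ is the
central charge of a stability condition whose slicing is within $\epsilon$ of
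$\cP$. It depends continuously on $Z'$ \cite[Theorems 1.2 and 7.1]{Bri07}.
\item[(S4)] For a fixed object, stability is an open condition and
semistability is a closed condition on $\sigma$; see
\cite[Proposition 3.3]{BM11}.
\end{enumerate}

\subsection{Inducing along finite functors}\label{subsec:inducing}

\begin{defi}
A functor $\Phi\colon\Dqc(X)\to\Dqc(Y)$ is \emph{finite} if it is a composition
of tensor products with nonzero vector bundles, pushforwards along finite
morphisms, and pullbacks along finite surjective morphisms. Here all varieties
are smooth and projective over an algebraically closed field, and the absolute
Frobenius is allowed as a morphism.
\end{defi}

A finite functor is exact for the standard t-structures, preserves colimits,
and kills no nonzero object. An object $M$ lies in $\Db(X)$ if and only if
$\Phi M$ lies in $\Db(Y)$. Moreover, $\Phi$ has a left adjoint $\Phi^L$ which
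preserves $\Db$. The case $\eta=0$ of the following theorem is due to
Polishchuk \cite[Section 2]{Pol07}.

\begin{theo}\label{thm:induce}
Let $\Phi$ be a finite functor, and let $\sigma=(Z,\cP)$ be a rational
stability condition on $\Db(Y)$ with respect to $(\Lambda,v)$. Assume that for
some $0\leq\eta\leq1/8$ we have
\[
\Phi\Phi^L\cP(\phi)\subset\cP(\geq\phi-\eta)\qquad\text{for all }\phi.
\]
Then there is a stability condition $\sigma'=(Z,\cP')$ on $\Db(X)$ with respect
to $(\Lambda,v\circ\Phi)$ such that:
\begin{enumerate}
\item\label{ind:window} $\Phi\cP'(\phi)\subset\cP([\phi-2\eta,\phi+2\eta])$ for
all $\phi$;
\item\label{ind:phases}
$\phi^-_\sigma(\Phi E)\leq\phi^-_{\sigma'}(E)\leq\phi^+_{\sigma'}(E)
\leq\phi^+_\sigma(\Phi E)$ for all $E\neq0$;
\item\label{ind:JH} if $0\to E_1\to E\to E_2\to0$ is exact in $\cP'(\phi)$ and
$\Phi E\in\cP(\phi)$, then $\Phi E_1$ and $\Phi E_2$ lie in $\cP(\phi)$.
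\end{enumerate}
\end{theo}

\begin{proof}
For $E\in\Db(X)$ we write $Z(E)$ for $Z(\Phi E)$.

\emph{Step 1: a family of t-structures.}
For $a\in\R$, the t-structure $(\cP(>a),\cP(\leq a))$ extends to a t-structure
$(\widehat\cP(>a),\widehat\cP(\leq a))$ on $\Dqc(Y)$ whose heart is the
ind-completion of the original heart \cite[Lemma C.2.4.3]{Lur}. The objects of
$\Phi^L\cP(>a)$ generate an aisle in $\Dqc(X)$ under sums, extensions, and
positive shifts \cite[Theorem A.1]{AJS03}. By assumption, $\Phi$ maps this
aisle into $\widehat\cP(>a-\eta)$. By adjunction, its right orthogonal is
$\Phi^{-1}\widehat\cP(\leq a)$.

Let $E'\to E\to E''$ be the corresponding decomposition of $E\in\Db(X)$. Choose
a rational direction $\theta\in[a,a+1/2]$, and take truncations with respect to
the heart $\widehat\cP((\theta-1,\theta])$. Then $\Phi E'$ lies in degrees
$\leq0$ and $\Phi E''$ in degrees $\geq0$. Hence
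\[
\tau^{<0}\Phi E'\cong\tau^{<0}\Phi E
\qquad\text{and}\qquad
H^0(\Phi E')\subset H^0(\Phi E).
\]
A noetherian abelian category is closed under subobjects in its ind-completion.
By (S1) we get $\Phi E'\in\Db(Y)$, and so $E'\in\Db(X)$. We thus obtain
t-structures $(\cU_a,\cV_a)$ on $\Db(X)$ with
\begin{equation}\label{eq:UV}
\Phi\,\cU_a\subset\cP(>a-\eta),\qquad \cV_a=\Phi^{-1}\cP(\leq a).
\end{equation}
The aisles $\cU_a$ decrease with $a$, and $\cU_{a+1}=\cU_a[1]$. If
$\Phi E\in\cP(>a)$, then $\Phi E''$ lies both in $\cP(>a)$ and in
$\cP(\leq a)$, so $E\in\cU_a$. Hence these t-structures are bounded.

\emph{Step 2: a torsion pair.}
Consider the heart $\cA=\cU_{-2/3}\cap\cV_{1/3}$. For $a\in[-2/3,1/3]$ it has
the torsion pair $(\cA\cap\cU_a,\cA\cap\cV_a)$. By \eqref{eq:UV}, a nonzero
$G\in\cA$ satisfies
\begin{equation}\label{eq:signs}
\begin{aligned}
\Im Z(G)&>0\ \text{ if }G\in\cU_\eta, &\qquad
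\Im Z(G)&\leq0\ \text{ if }G\in\cV_0,\\
\Re Z(G)&>0\ \text{ if }G\in\cU_{-1/3}, &
\Im Z(G)&<0\ \text{ if }G\in\cV_{-1/3}.
\end{aligned}
\end{equation}
For $E\in\cA$, let $E^\sharp$ be its largest subobject in $\cU_{-1/3}$. Then
$\Im Z(E^\sharp)\geq\Im Z(E)$, with equality only if $E^\sharp=E$. On the set
of subobjects of $E$ lying in $\cU_{-1/3}$, the function $\Re Z$ is strictly
increasing, takes values in a discrete group, and lies between $0$ and
$\Re Z(E^\sharp)$. Therefore
\begin{equation}\label{eq:chain}
\text{chains of subobjects of $E$ lying in $\cU_{-1/3}$ are finite.}
\end{equation}

Let $\cT\subset\cA$ consist of the objects all of whose nonzero quotients have
$\Im Z>0$. It is closed under quotients and extensions, and
$\cA\cap\cU_\eta\subset\cT\subset\cU_0$. By \eqref{eq:chain} every object has a
maximal subobject in $\cT$, so $\cT$ is part of a torsion pair $(\cT,\cF)$.

We claim that $\Im Z(E)\leq0$ for $E\in\cF$. If not, then by \eqref{eq:chain}
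there is a minimal subobject $G\subset E$ with $G\in\cU_{-1/3}$ and
$\Im Z(G)>0$. If $G/G'$ were a nonzero quotient with $\Im Z\leq0$, then
$(G')^\sharp$ would contradict minimality. So $G\in\cT$, which is impossible.
If moreover $E\in\cF$ is nonzero with $\Im Z(E)=0$, then the claim applied to
$E^\sharp$ gives $E=E^\sharp$, and hence $\Re Z(E)>0$.

\emph{Step 3: the slicing.}
By Step 2, $Z$ is a stability function on the tilted heart
$\cB=\langle\cF[1],\cT\rangle$. We check that $\cB$ is noetherian. Let
$E_1\subset E_2\subset\cdots$ be subobjects of $E\in\cB$. The numbers
$\Im Z(E_j)$ stabilize, so after dividing by one of the $E_j$ we may assume
that they vanish. Then $E_j=G_j[1]$, where the $G_j\in\cF\cap\cU_{-1/3}$ form a
chain of subobjects of $H^{-1}_\cA(E)$. This chain is finite by
\eqref{eq:chain}. By (S1), the pair $(Z,\cB)$ defines a slicing $\cP'$.

\emph{Step 4: comparison of phases.}
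The aisle with heart $\cB$ lies between $\cU_\eta$ and $\cU_0$. Hence
$\cB\subset\cU_0\cap\cV_{1+\eta}$, and $(\cB\cap\cU_a,\cB\cap\cV_a)$ is a
torsion pair in $\cB$ for $\eta\leq a\leq1$. For such $a$ and for
$0\neq G\in\cB$, we claim that
\begin{equation}\label{eq:arg}
\tfrac1\pi\arg Z(G)>a-\eta\ \text{ if }G\in\cU_a,\qquad
\tfrac1\pi\arg Z(G)\leq a\ \text{ if }G\in\cV_a.
\end{equation}
Decomposing $G$ by the torsion pair at $1/2$, we may assume that $G$ lies in
$\cU_{1/2}$ or in $\cV_{1/2}$. The phases of $\Phi G$ then lie in
$(1/2-\eta,1+\eta]$ or in $(-\eta,1/2]$. Both intervals have length less than
$1$, so $\frac1\pi\arg Z(G)$ lies between the extreme phases of $\Phi G$. Now
\eqref{eq:arg} follows from \eqref{eq:UV}.

Let $E\in\cP'(\phi)$ with $\phi\in(0,1]$. If $\phi+\eta\leq1$, then
\eqref{eq:arg} gives $E\in\cV_{\phi+\eta}$; otherwise
$E\in\cV_{1+\eta}\subset\cV_{\phi+2\eta}$. If $\phi>\eta$, then \eqref{eq:arg}
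gives $E\in\cU_a$ for all $a<\phi$; otherwise we use $E\in\cU_0$. In all cases
\eqref{ind:window} follows from \eqref{eq:UV}. Since $2\eta\leq1/4$, the
Harder--Narasimhan factors $G_j$ of $\Phi E$ satisfy
$\sum|Z(G_j)|\leq\sqrt2\,|Z(E)|$. This gives the support property.

Finally, let $E_1\to E\to E_2$ be a triangle with $0\neq E_1\in\cP'(\psi)$ and
$E_2\in\cP'(\leq\psi)$. By \eqref{ind:window} we have
$\phi^+_\sigma(\Phi E_1)\geq\psi$, with equality only if
$\Phi E_1\in\cP(\psi)$. We also have $\Phi E_2[-1]\in\cP(<\psi)$. Hence
\[
\psi\leq\phi^+_\sigma(\Phi E_1)\leq\phi^+_\sigma(\Phi E).
\]
Together with the dual statement for $\phi^-$, this proves \eqref{ind:phases}
and \eqref{ind:JH}.
\end{proof}

\subsection{Lifting to characteristic zero}\label{subsec:lifting}

Let $R$ be a complete discrete valuation ring with uniformizer $\varpi$,
algebraically closed residue field, and fraction field $K$ of characteristic
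zero. Let $\cX$ be smooth and projective over $R$, with special fiber
$\iota\colon X_0\to\cX$ and geometric generic fiber $X$. A \emph{reduction} of
$E\in\Db(X)$ is the restriction to $X_0$ of an object of $\Db(\cX_{R'})$ with
geometric generic fiber $E$, where $R'$ is the valuation ring of a finite
extension of $K$. Taking reductions defines the specialization map
$\spe\colon\mathrm K_0(X)\to\mathrm K_0(X_0)$.

The next result is in the spirit of the theory of families of t-structures of
\cite{AP06}. Work on deforming stability conditions is announced in
\cite{LMPSZ25}; we give a proof of the statement that we need.

\begin{theo}\label{thm:lift}
Let $\sigma=(Z,\cP)$ be a rational stability condition on $\Db(X_0)$ with
respect to $(\Lambda,v)$. Let $\widetilde\cP(\phi)\subset\Db(X)$ consist of the
objects having a reduction in $\cP(\phi)$. Then $(Z,\widetilde\cP)$ is a
stability condition with respect to $(\Lambda,v\circ\spe)$. If $E_0$ is a
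reduction of $E\neq0$, then the phases of $E$ lie in
$[\phi^-_\sigma(E_0),\phi^+_\sigma(E_0)]$, and $E$ is stable if $E_0$ is.
\end{theo}

\begin{proof}
Write $\cD=\Db(\cX)$, and let $\cD_\tor\subset\cD$ be the subcategory of
objects supported on $X_0$. In Steps 1--3, $\cA\subset\Db(X_0)$ is any
noetherian heart of a bounded t-structure.

\emph{Step 1: torsion objects.}
For $G,G'\in\cA$, the triangle $G[1]\to\iota^*\iota_*G\to G$ shows that
$\Hom(\iota_*G,\iota_*G'[j])=\Hom(G,G'[j])$ for $j\leq0$. So $\iota_*\cA$ is an
admissible abelian subcategory of $\cD_\tor$, and it generates $\cD_\tor$. By
\cite[1.3.13--1.3.14]{BBD82}, its extension closure $\cA_\tor$ is the heart of
a bounded t-structure, for which $\iota_*$ is exact. The cone of $\varpi$ on an
object $M$ is $M\otimes R/\varpi=\iota_*\iota^*M$. Hence the objects of
$\cA_\tor$ killed by $\varpi$ are exactly those of $\iota_*\cA$. In particular,
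$\iota_*\cA$ is closed under subobjects, and $\cA_\tor$ is noetherian.

\emph{Step 2: a t-structure on $\cD$.}
Let $\cD^{\leq0}$ consist of the $E$ with $\iota^*E$ in degrees $\leq0$ with
respect to $\cA$. By adjunction, it is the left orthogonal of
$\cD_\tor^{\geq1}$. For $E\in\cD^{\leq0}$, set
\[
E_m=E\otimes R/\varpi^m\in\cD_\tor^{\leq0},\qquad M_m=H^0(E_m).
\]
Then $M_m/\varpi^jM_m=M_j$ for $j\leq m$. The objects
$\mathrm{gr}^j=\varpi^jM_{j+1}$ form a sequence of surjections under
multiplication by $\varpi$. By Step 1 there is an $m_0$ such that
\begin{equation}\label{eq:gr}
\varpi\colon\mathrm{gr}^j\to\mathrm{gr}^{j+1}
\text{ is an isomorphism for }j\geq m_0.
\end{equation}
For $m>m_0$, let $J_m$ be the kernel of $\varpi$ on $M_m$. Its image in
$M_{m_0}$ is the kernel of $\varpi\colon M_{m_0}\to M_{m_0+1}$, which does not
depend on $m$. By \eqref{eq:gr}, the kernel of $J_m\to M_{m_0}$ is
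$\varpi^{m-1}M_m$, which maps to zero in $M_{m-1}$. So the pro-object $(J_m)$
is essentially constant. The cohomology objects of $M_m\otimes R/\varpi$ are
$J_m$ in degree $-1$ and $M_1$ in degree $0$. Hence the pro-object
$(M_m\otimes R/\varpi)$ is essentially constant too.

It follows that $\lim M_m\in\Dqc(\cX)$ is a $\varpi$-complete object with
bounded coherent restriction to $X_0$. By Grothendieck's existence theorem for
perfect complexes \cite[Section 8.5]{Lur}, such an object is the completion of
some $M\in\cD$, and
\begin{equation}\label{eq:complete}
\RHom(G,M)=\lim\RHom(G,M_m)\qquad\text{for all }G\in\cD.
\end{equation}
In particular $M$ is right orthogonal to $\cD^{\leq-1}$, and the maps
$E\to M_m$ give a triangle $E'\to E\to M$. The object $E'\otimes R/\varpi$ is
the limit of the pro-object $((\tau^{\leq-1}E_m)\otimes R/\varpi)$. This
pro-object is the fiber of a map of essentially constant ones, so its limit is
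a retract of one of its terms. Thus $E'\in\cD^{\leq-1}$.

If $\iota^*E$ lies in degrees $[-a,0]$ with $a\geq0$, then $\iota^*E'$ lies in
degrees $[-a,-1]$, because $\iota^*M$ lies in degrees $[-1,0]$. An object of
$\cD$ with zero restriction to $X_0$ vanishes, so iterating the construction
terminates. Hence $\cD^{\leq0}$ is the aisle of a bounded t-structure. Its
heart $\cA_R$ contains $\cA_\tor$, and it contains every $E$ with
$\iota^*E\in\cA$.

\emph{Step 3: the generic fiber.}
Let $E\in\cA_R$, so that $E=M$ and $M_m=E/\varpi^mE$. By \eqref{eq:gr}, the
kernel of $\varpi$ on $\varpi^{m_0}E$ is contained in $\varpi^mE$ for every
$m$. It therefore vanishes, by \eqref{eq:complete}. Thus $E$ has a
\emph{torsion-free} quotient, meaning one on which $\varpi$ is injective, with
the same generic fiber. If $E$ is torsion-free, then $\iota^*E\in\cA$.

The category $\Db(\cX_K)$ is obtained from $\cD$ by inverting $\varpi$. So it
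inherits a bounded t-structure, whose heart $\cA_K$ is obtained from $\cA_R$ by
inverting $\varpi$. Every nonzero object of $\cA_K$ has a nonzero reduction in
$\cA$. If $E\in\cA_R$ is torsion-free, then subobjects of $E_K$ correspond to
subobjects of $E$ with torsion-free quotient. These restrict to subobjects of
$\iota^*E$, and strict inclusions remain strict. Hence $\cA_K$ is noetherian.

\emph{Step 4: conclusion.}
Apply the above to $\cP((\theta,\theta+1])$ for each rational direction
$\theta$. We obtain hearts $\cA^\theta_K$, whose aisles decrease with $\theta$.
On nonzero objects of $\cA_K^\theta$, the function $Z\circ\spe$ is nonzero with
argument in $(\pi\theta,\pi\theta+\pi]$. By (S1), it is a stability function
with the Harder--Narasimhan property on $\cA^0_K$.

Let $E\in\cA^0_K$ be semistable of phase $\phi$, which is a rational direction.
In the torsion pair $(\cA_K^0\cap\cA_K^\phi,\cA_K^0\cap\cA_K^{\phi-1})$, the
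torsion part of $E$ vanishes by semistability. So $E$ has a reduction in
$\cP((\phi-1,\phi])$. Its central charge has phase $\phi$, so this reduction
lies in $\cP(\phi)$.

Every object of $\Db(X)$ is defined over a finite extension of $K$, so we have
produced Harder--Narasimhan filtrations for $\widetilde\cP$. The required
vanishing of morphisms and the bounds on phases follow from semicontinuity of
$\Hom$. The support property is inherited from $\sigma$. Finally, if $E$ has a
reduction $E_0\in\cP(\phi)$, then by Step 3 a nonzero proper subobject of $E$
in $\widetilde\cP(\phi)$ gives one of $E_0$ in $\cP(\phi)$.
\end{proof}

\section{Phases on powers of an elliptic curve}\label{sec:elliptic}

In this section we measure how fast phases move under tensoring by line
bundles. What matters later is that the bound in Proposition~\ref{prop:lip}
does not depend on the ground field.

Let $C$ be an elliptic curve with origin $o$ over an algebraically closed
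field, and let $A=C^N$. Let $L_j$ be the pullback of $\cO_C(o)$ from the $j$th
factor, and let $h_j$ be its numerical class. We use the lattice
$\Lambda=\Z^{2^N}$ and the map
\[
v(G)=\Big(\int_A\prod_{j\in J}h_j\cdot\ch(G)\Big)_{J\subset\{1,\dots,N\}}.
\]
For $z\in\C^N$ we set $Z_z(G)=-\int_Ae^{-\sum z_jh_j}\ch(G)$. This is an affine
function of each variable $z_j$ separately.

\subsection{The standard family}

We rely on the following results.

\begin{theo}\label{thm:known}
For stability conditions on $\Db(A)$ with respect to $(\Lambda,v)$:
\begin{enumerate}
\item\label{known:points} all skyscraper sheaves are stable of the same phase
\cite{FLZ22};
\item\label{known:unique} this phase and the central charge determine the
stability condition \cite[Theorem 1.1]{LMPSZ25};
\item\label{known:fiber} if an object is supported on a fiber of a projection
$A\to C$, then so are its Harder--Narasimhan factors
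\cite[Proposition 3.1]{LMPSZ25};
\item\label{known:exists} there is one with central charge
$Z_{(\ii,\dots,\ii)}$ and skyscraper sheaves of phase $1$ \cite{Liu21},
\cite[Theorem 4.5]{LMPSZ25}.
\end{enumerate}
\end{theo}

By \eqref{known:unique}, all these stability conditions are invariant under
translations and under $\mathrm{Pic}^0(A)$. We denote by $\sigma_z=(Z_z,\cP_z)$
the one with central charge $Z_z$ and skyscraper sheaves of phase $1$, when it
exists, and by $\phi^\pm_z$ its extreme phases. Let $[m]_j$ be multiplication
by $m\geq1$ on the $j$th factor, and let $S_j$ be the Fourier--Mukai transform
along the $j$th factor. The transformation rules \eqref{op:twist} and
\eqref{op:isogeny} below are one-variable versions of those in
\cite[Section 5]{Li26}.

\begin{lemm}\label{lem:family}
The stability condition $\sigma_z$ exists for all $z\in\HH^N$ and depends
continuously on $z$. If $z'$ differs from $z$ only in the $j$th coordinate, then
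for $0\neq G\in\Db(A)$:
\begin{enumerate}
\item\label{op:twist} $\phi^\pm_{z'}(G)=\phi^\pm_z(G\otimes L_j^{-1})$ if
$z'_j=z_j+1$;
\item\label{op:isogeny} $\phi^\pm_{z'}(G)=\phi^\pm_z([m]_{j*}G)$ and
$\phi^\pm_{z'}([m]_j^*G)=\phi^\pm_z(G)$ if $z'_j=m^2z_j$;
\item\label{op:FM} $\phi^\pm_z(S_jG)=\phi^\pm_{z'}(G)-1+\frac1\pi\arg z_j$ if
$z'_j=-1/z_j$.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose first that $z\in\Q[\ii]^N$. In each case we show that $\sigma_z$ exists
if and only if $\sigma_{z'}$ does, and that the formulas then hold. This is
clear for \eqref{op:twist}.

For \eqref{op:isogeny}, we have $Z_z\circ[m]_{j*}=Z_{z'}$ and
$Z_{z'}\circ[m]_j^*=m^2Z_z$. The bundle $[m]_*\cO_C$ is invariant under
translations, so it is an iterated extension of line bundles of degree zero
\cite{Muk78}. The kernel of $[m]^*[m]_*$ is the structure sheaf of
$C\times_CC\cong C\times C[m]$, which is an iterated extension of structure
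sheaves of graphs of translations. Thus Theorem~\ref{thm:induce} applies with
$\eta=0$ to both $[m]_{j*}$ and $[m]_j^*$. Both functors act on $\Lambda$ by
injective maps, so the induced stability conditions have the support property
with respect to $(\Lambda,v)$.

For \eqref{op:FM}, the transform on $C$ sends rank and degree $(r,d)$ to
$(d,-r)$. Hence $S_j$ acts on $\Lambda$, and $Z_z\circ S_j=-z_jZ_{z'}$. So
$\sigma_z$ and $\sigma_{z'}$ correspond under $S_j$, up to the action of $\C$.
To determine the shift of phases, note that $S_j$ sends a skyscraper sheaf to a
line bundle on a curve, of central charge $z_j$. This object has nonzero maps
to $\cO_x$ and from $\cO_x[-1]$, for $x$ on the curve. Its phase therefore lies
in $[0,1]$, and equals $\frac1\pi\arg z_j$.

In particular, $\sigma_z$ exists when $z=g(\mathbf i)$, where
$\mathbf i=(\ii,\dots,\ii)$ and $g$ acts on each coordinate by a map
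$\zeta\mapsto c^2\zeta+d$ with $c\in\Q^\times$ and $d\in\Q$. Composing the
functors in \eqref{op:twist} and \eqref{op:isogeny}, we get a functor $\Psi$
with $\Psi\cP_{g(\mathbf i)}(\phi)\subset\cP_{\mathbf i}(\phi)$, such that
$Z_w\circ\Psi$ is a fixed positive multiple of $Z_{g(w)}$ for all $w$. Given
any $z\in\HH^N$, we can choose $g$ with $g^{-1}(z)$ arbitrarily close to
$\mathbf i$. For $\sigma_{g(\mathbf i)}$-semistable $G$, the ratio
\[
Z_z(G)/Z_{g(\mathbf i)}(G)=Z_{g^{-1}(z)}(\Psi G)/Z_{\mathbf i}(\Psi G)
\]
is then uniformly close to $1$, by the support property of
$\sigma_{\mathbf i}$. So $\sigma_z$ exists by (S3). Continuity follows from
(S3) and Theorem~\ref{thm:known}\eqref{known:unique}, and it extends the
formulas to all $z$.
\end{proof}

\subsection{A bound on the variation of phases}

Let $e_1,\dots,e_N$ be the standard basis of $\C^N$.

\begin{prop}\label{prop:lip}
For $z\in\HH^N$, $t\geq0$, and $0\neq G\in\Db(A)$, we have
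\[
\phi^\pm_z(G)-\frac{t}{\pi\Im z_j}\leq\phi^\pm_{z+te_j}(G)\leq\phi^\pm_z(G).
\]
In particular, for an integer $d\geq0$, tensoring by $L_j^{-d}$ lowers
$\sigma_z$-phases by at most $d/(\pi\Im z_j)$.
\end{prop}

\begin{proof}
By continuity we may assume that $z\in\Q[\ii]^N$ and $t\in\Q$.

For $t=1$ the upper bound is \cite[Lemma 2.3]{Li26}, whose argument works in
any characteristic. Namely, let $G\in\cP_z(\phi)$, and let $G_o$ be the cone of
$G\otimes L_j^{-1}\to G$. If $G_o\neq0$, let $T$ be its first
Harder--Narasimhan factor. By Theorem~\ref{thm:known}\eqref{known:fiber} we
have $T\otimes L_j\cong T$. So $T$ has a nonzero map to $G$ or to $G[1]$, and
its phase is at most $\phi+1$. Thus
$\cP_z(\phi)\otimes L_j^{-1}\subset\cP_z(\leq\phi)$, and by adjunction
$\cP_z(\phi)\otimes L_j\subset\cP_z(\geq\phi)$. This gives the upper bound for
integral $t$, and Lemma~\ref{lem:family}\eqref{op:isogeny} extends it to
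rational $t$.

For the lower bound, we use parts \eqref{op:twist} and \eqref{op:isogeny} of
Lemma~\ref{lem:family} to reduce to the case $z_j=-t/2+\ii y$; this does not
change $t/\Im z_j$. Put $w=z+te_j$. Then
\[
(-1/z_j)-(-1/w_j)=t/|z_j|^2
\]
is a nonnegative rational number. Applying the upper bound to $S_j^{-1}G$ and
using Lemma~\ref{lem:family}\eqref{op:FM}, we obtain
\[
\phi_z^\pm(G)-\phi^\pm_w(G)\leq\frac{\arg z_j-\arg w_j}{\pi}
=\frac2\pi\arctan\frac{t}{2y}\leq\frac{t}{\pi y}.\qedhere
\]
\end{proof}

\begin{coro}\label{cor:derivatives}
Let $z\in\HH^N$ and $y=\Im z\in\R^N$. If
$G\in\cP_z([\phi-1/4,\phi+1/4])$, then for all $\ell\geq1$,
\[
\Big|\frac{d^\ell}{dt^\ell}Z_{z+ty}(G)\big|_{t=0}\Big|
\leq2(2N)^{2\ell}\,|Z_z(G)|.
\]
\end{coro}

\begin{proof}
Let $\delta=1/(4N)$. For $\epsilon\in\{\pm1\}^N$, let $c_\epsilon$ be the
central charge of $G$ at the point $z+\delta\sum\epsilon_jy_je_j$. By
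Proposition~\ref{prop:lip}, each $c_\epsilon$ lies in the sector of half-angle
$\pi/4+1/4<\pi/3$ around $e^{\ii\pi\phi}$. Since $Z_z$ is affine in each
variable, the average of the $c_\epsilon$ is $Z_z(G)$. So the average of the
$|c_\epsilon|$ is at most $2|Z_z(G)|$.

For distinct indices $j_1,\dots,j_\ell$, the average of
$\epsilon_{j_1}\cdots\epsilon_{j_\ell}c_\epsilon$ equals
$\delta^\ell y_{j_1}\cdots y_{j_\ell}\,
\partial_{j_1}\cdots\partial_{j_\ell}Z_z(G)$. Derivatives with a repeated index
vanish. Summing over at most $N^\ell$ tuples gives the claim.
\end{proof}

\section{A vanishing theorem in large characteristic}\label{sec:vanishing}

We now prove the vanishing theorem through which curvature controls the
Frobenius morphism. Positivity of a vector bundle $V$ does not by itself force
the vanishing of the higher cohomology of $F^*V$; this is the subject of
Frobenius amplitude \cite{Ara04}. Under a two-sided bound on $V$, we show that
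a controlled twist is enough. The proof uses the classical principle that
tensoring with a Steinberg module produces good filtrations; see
\cite[II.3]{Jan03} for the background.

For a representation $M$ of $\mathrm{GL}_n$ and a bundle $V$ of rank $n$, we
write $M(V)$ for the associated bundle, so that the standard representation
gives $V$.

\begin{theo}\label{thm:vanishing}
Let $\cX$ be smooth and projective of relative dimension $n$ over a finitely
generated $\Z$-algebra, with an ample divisor $H$. Let $V$ and $G$ be vector
bundles on $\cX$, with $V$ of rank $n$. Let $s\in\Q_{>0}$, and assume that on
every geometric fiber
\[
(\wedge^jV)\langle jsH\rangle\quad(1\leq j\leq n)
\qquad\text{and}\qquad(\det V)^{-1}\langle sH\rangle
\]
are nef. Then there is a $p_0$ with the following property. Let $X_0$ be a
geometric fiber over a field $k$ of characteristic $p\geq p_0$, and let $M$ be
a finite-dimensional representation of $\mathrm{GL}_n$ over $k$ with weights in
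$[0,p-1]^n$. Then
\[
H^i(X_0,M(V)\otimes G(dH))=0\qquad\text{for all }i>0\text{ and }d\geq2n^3ps.
\]
\end{theo}

\begin{proof}
Let $\Fl\to\cX$ be the flag bundle of $V$, with tautological quotients $Q_j$ of
rank $j$. For $\lambda\in\Z^n$ let
$L_\lambda=\bigotimes_j(\det Q_j)^{\lambda_j-\lambda_{j+1}}$, where
$\lambda_{n+1}=0$, and let $|\lambda|=\sum\lambda_j$. The hypotheses show that
the following classes are nef on all fibers:
\begin{equation}\label{eq:nef}
L_\lambda+|\lambda|sH\quad\text{for }\lambda_1\geq\dots\geq\lambda_n\geq0,
\qquad\text{and}\qquad L_{(-1,\dots,-1)}+sH.
\end{equation}
For dominant $\lambda$, let $\nabla(\lambda)$ be the dual Weyl module. By
Kempf's theorem \cite[II.4.5]{Jan03}, the derived pushforward of $L_\lambda$ to
$X_0$ is $\nabla(\lambda)(V)$.

\emph{Step 1: a resolution.}
Let $\rho=(n-1,\dots,1,0)$, and put
\[
\lambda=(2p-1)\rho,\qquad\lambda^*=\lambda-(2p-1)(n-1)\cdot(1,\dots,1).
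\]
By the Andersen--Haboush identity \cite[II.3.19]{Jan03}, $\nabla(\lambda)$ is
the tensor product of the Steinberg module $\nabla((p-1)\rho)$ with the
Frobenius twist of $\nabla(\rho)$. For $p\geq2n$ the module $\nabla(\rho)$ is
simple \cite[II.5.6]{Jan03}. Hence $\nabla(\lambda)$ is simple, by Steinberg's
tensor product theorem \cite[II.3.17]{Jan03}. Its twist $\nabla(\lambda^*)$ is
simple too, and comparing highest weights shows that it is the dual of
$\nabla(\lambda)$.

Evaluation is thus a surjection
$Q\coloneqq\nabla(\lambda)\otimes\nabla(\lambda^*)\to k$. Alternating sums of
evaluation maps give a complex of representations
\[
\cdots\to Q^{\otimes2}\otimes M\to Q\otimes M\to M\to0.
\]
It is exact, since any vector of $Q$ mapping to $1$ defines a contracting
homotopy of the underlying vector spaces. As $\dim X_0=n$, it suffices to prove
the vanishing for $Q^{\otimes j}\otimes M$ with $1\leq j\leq n$.

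\emph{Step 2: reduction to line bundles.}
Let $Y$ be the $2j$-fold fiber product of $\Fl$ over $\cX$. The pullback of
$M(V)$ to the flag bundle is filtered by the line bundles $L_\mu$, where $\mu$
runs over the weights of $M$. By Kempf's theorem and the projection formula, it
is enough to show that $\mathscr L\otimes G$ has no higher cohomology on the
fiber $Y_0$, where
\[
\mathscr L=(L_{\lambda+\mu}\boxtimes L_{\lambda^*})\boxtimes
(L_\lambda\boxtimes L_{\lambda^*})^{\boxtimes(j-1)}\otimes\cO(dH).
\]
This line bundle is defined on all of $Y$.

Fix $b>0$ such that $\mathscr H=L_\rho^{\boxtimes2j}\otimes\cO(bH)$ is ample on
$Y$. By Fujita's vanishing theorem over a noetherian ring
\cite[Theorem 1.5]{Kee03}, there is an $m$ such that
$G\otimes\mathscr H^m\otimes\mathscr L'$ has no higher cohomology on $Y$ for
every fiberwise nef line bundle $\mathscr L'$. By flatness, the same then holds
on every fiber. The numbers $b$ and $m$ do not depend on $p$.

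\emph{Step 3: nefness.}
It remains to check that $\mathscr L\otimes\mathscr H^{-m}$ is fiberwise nef
for large $p$. If $p\geq m$, then $\lambda-m\rho$ and $\lambda+\mu-m\rho$ are
dominant with nonnegative entries. We have $|\lambda|\leq pn(n-1)$ and
$|\mu|\leq np$. By \eqref{eq:nef}, the exterior product appearing in
$\mathscr L\otimes\mathscr H^{-m}$ becomes nef after adding $sH$ times
\[
j\big(2pn(n-1)+2p(n-1)\big)+np\leq(2n^3-n)p.
\]
The available twist is $(d-mb)H$, which suffices as soon as $nps\geq mb$.
\end{proof}

\section{Descent along the Frobenius morphism}\label{sec:frobenius}

In this section we prove the results stated in the introduction. We construct a
finite functor in Section~\ref{subsec:functor} and check in
Section~\ref{subsec:estimate} that it nearly preserves phases. Throughout, $X$,
$B$, $\omega$, and $r$ are as in Theorem~\ref{thm:main}.

\subsection{Construction of the functor}\label{subsec:functor}

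Let $\mathrm N^*(X)$ be the ring of rational cycles modulo numerical
equivalence. The following lemma will be used both to cancel Todd classes and
to obtain the full support property.

\begin{lemm}\label{lem:bundle}
For every $\gamma\in1+\mathrm N^{>0}(X)$ there is a vector bundle
$W=\bigoplus_\alpha W_\alpha$ such that $\ch(W)=\rk(W)\,\gamma$ and the classes
$\ch(W_\alpha)$ span $\mathrm N^*(X)$.
\end{lemm}

\begin{proof}
For any bundle $V$ there are exact sequences of bundles
\[
0\to V_1\to\cO(-m)^{\oplus a}\to V\to0,\qquad
0\to\cO(-m)\to\cO^{\oplus b}\to V_2\to0.
\]
Then $V\oplus V_1\oplus V_2^{\oplus a}$ has the Chern character of a trivial
bundle. Hence there is a bundle $V=\bigoplus V_\alpha$ with $\ch(V)=\rk(V)$,
whose summands are nonzero and have Chern characters spanning
$\mathrm N^*(X)$.

The set of classes $\ch(V')/\rk(V')$, for nonzero bundles $V'$, is closed under
products and under rational convex combinations. By the previous paragraph, it
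contains a neighborhood of $1$ in $1+\mathrm N^{>0}(X)$. So it contains
$\gamma^{1/m}$ for large $m$, and hence $\gamma=\ch(V')/\rk(V')$ for some $V'$.
Take $W_\alpha=V'\otimes V_\alpha$.
\end{proof}

We now make a series of choices over $\C$, all independent of the prime $p$.

\emph{Divisors.}
In the smallest rational subspace containing $B$ and $\omega$, choose a basis
of very ample classes $H_1,\dots,H_r$ such that
\[
\omega=\sum a_jH_j\ \text{ with all }a_j>0,\qquad
\tfrac87a_1H_1-\omega\ \text{ is ample.}
\]
To do so, take a rational simplicial cone of ample classes with $\omega$ in its
interior. Then replace its first ray by a rational ray of the form
$\R_{>0}(\omega-\sum_{j\geq2}a_jH_j)$ with small $a_j>0$. Write
$B=\sum b_jH_j$. Choose a rational number
\begin{equation}\label{eq:s}
s<\frac{a_1}{7n^4}\qquad\text{such that}\qquad
sH_1-\frac{\omega}{8n^4}\ \text{ is ample.}
\end{equation}
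By \eqref{eq:hyp}, $T_X\langle sH_1\rangle$ and $K_X+sH_1$ are ample. Hence so
is $(\wedge^jT_X)\langle jsH_1\rangle$ for $1\leq j\leq n$.

\emph{Finite maps.}
Let $P=(\PP^n)^r$, and let $f\colon X\to P$ be a finite morphism whose $j$th
component is given by $n+1$ general sections of $H_j$. Let $W$ be given by
Lemma~\ref{lem:bundle} for $\gamma=f^*\td(P)\cdot\td(X)^{-1}$.

Let $C$ be an elliptic curve, and put $N=nr$ and $A=C^N$. We group the factors
of $A$ into $r$ blocks of size $n$. Let $q\colon A\to P$ be the quotient by
$\Gamma=(\{\pm1\}^n\rtimes\mathfrak S_n)^r$. The pullback of the $j$th
hyperplane bundle is the product of the $L_i^2$ over the $j$th block. The left
adjoint of $q^*$ is $q_!=q_*(-\otimes\cO(K_{A/P}))$.

The kernel of $q^*q_!$ is a coherent sheaf on $A\times A$, supported on the
graphs of the elements of $\Gamma$. So it has a finite filtration whose factors
are coherent sheaves on individual graphs. Put $L=\bigotimes L_i$. A coherent
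sheaf on $A$ has a left resolution by sums of negative powers of $L$, and it is
a direct summand of any sufficiently long stupid truncation of this resolution.
Hence there is an integer $e$ with the following property:
\begin{itemize}
\item[$(*)$] The kernel of $q^*q_!$ is obtained by finitely many extensions and
passages to direct summands from the kernels of the functors
$g^*(-)\otimes L^{-m}[i]$, with $g\in\Gamma$, $0\leq m\leq e$, and $i\geq0$.
\end{itemize}

\emph{Reduction modulo $p$.}
All of these data, including the triangles and splittings in $(*)$, are defined
over a finitely generated subring $S\subset\C$. After localizing $S$, we may
assume that it is smooth over $\Z$, and that the smoothness, finiteness, and
ampleness statements above, as well as $(*)$, hold on all fibers.

Let $p$ be a large prime, and let $R$ be the ring of Witt vectors of
$\overline{\mathbb F}_p$, with fraction field $K$. Choose an
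$\overline{\mathbb F}_p$-point of $S$, and lift \'etale coordinates at this
point to algebraically independent elements of $R$. This gives an embedding
$S\hookrightarrow R$. It extends to an isomorphism $\C\cong\overline K$, since
both fields are algebraically closed of the same transcendence degree over $S$.
Thus $X$ is the geometric generic fiber of a smooth projective $R$-scheme, as
in Section~\ref{subsec:lifting}.

We denote special fibers by $X_0$, $P_0$, $A_0$, and keep the names of the maps
and bundles. With $F$ the absolute Frobenius of $X_0$, we define the finite
functor
\[
\Phi\colon\Dqc(X_0)\to\Dqc(A_0),\qquad\Phi(E)=q^*f_*(W\otimes F^*E).
\]
It is the direct sum of the functors $\Phi_\alpha$ defined using the
$W_\alpha$.

Let $z\in\HH^N$ have coordinates $2p(b_j+\ii a_j)$ on the $j$th block, and let
$y=\Im z$. Let $E_0$ be a reduction of $E\in\Db(X)$. We have
$\ch_i(F^*E_0)=p^i\ch_i(E_0)$. So the Grothendieck--Riemann--Roch theorem and
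the choice of $W$ give
\begin{equation}\label{eq:charge}
Z_{z+ty}(\Phi E_0)=p^n\deg(q)\rk(W)\cdot Z_{B+t\omega,\omega}(E)
\qquad\text{for all }t\in\R.
\end{equation}
In the same way, $v(\Phi_\alpha E_0)$ depends only on the numerical class of
$E$, and one of its components is
\[
\deg(q)\int_X\Big(\sum_ip^i\ch_i(E)\Big)\ch(W_\alpha)\,\gamma^{-1}.
\]
Since the $\ch(W_\alpha)$ span $\mathrm N^*(X)$, these numbers determine the
numerical class of $E$. Therefore
\begin{equation}\label{eq:norm}
\|E\|\coloneqq\sum_\alpha\|v(\Phi_\alpha E_0)\|
\end{equation}
defines a norm on $\Knum(X)_\R$.

\subsection{The phase estimate}\label{subsec:estimate}

\begin{prop}\label{prop:estimate}
If $p$ is sufficiently large, then
$\Phi\Phi^L\cP_z(\phi)\subset\cP_z(\geq\phi-1/10)$ for all $\phi$.
\end{prop}

\begin{proof}
The left adjoint of $F^*$ is $F_*(-\otimes\cO((1-p)K_{X_0}))$, so
\[
\Phi\Phi^L(G)=q^*f_*\Big(W\otimes F^*F_*\big(\cO((1-p)K_{X_0})\otimes
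W^\vee\otimes f^*q_!G\big)\Big).
\]
The kernel of $F^*F_*$ is the structure sheaf of the fiber product of $F$ with
itself. Filter it by the powers of the ideal of the diagonal. The graded pieces
are the truncated symmetric powers $\mathrm T^l(\Omega)$, that is, the graded
pieces of the symmetric algebra of $\Omega_{X_0}$ modulo $p$th powers of
$1$-forms. This is the canonical filtration of \cite{Sun08}, which is also used
in \cite{LLPZ26}. We have
\[
\mathrm T^l(\Omega)\otimes\cO((1-p)K_{X_0})=M_l(T_{X_0})
\]
for a representation $M_l$ with weights in $[0,p-1]^n$. By the projection
formula, $\Phi\Phi^L(G)$ is an iterated extension of the objects
\begin{equation}\label{eq:pieces}
q^*\mathscr G_l\otimes q^*q_!G,\qquad\text{where }\
\mathscr G_l=f_*\big(M_l(T_{X_0})\otimes W\otimes W^\vee\big).
\end{equation}

By Theorem~\ref{thm:known}\eqref{known:unique}, $\sigma_z$ is
$\Gamma$-invariant. So $(*)$ and Proposition~\ref{prop:lip} show that $q^*q_!$
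lowers phases by at most $O(1/p)$.

For $I=(i_1,\dots,i_r)\in[0,n]^r$, let
$\Omega^I=\Omega^{i_1}(i_1)\boxtimes\dots\boxtimes\Omega^{i_r}(i_r)$ on $P$. We
apply Theorem~\ref{thm:vanishing} over $S$ to the tangent bundle, the divisor
$H_1$, and the auxiliary bundle
$W\otimes W^\vee\otimes\bigoplus_If^*\Omega^I$. For large $p$ and
$d=\lceil2n^3ps\rceil$, it gives
\[
H^i\big(P_0,\mathscr G_l(d,0,\dots,0)\otimes\Omega^I\big)=0
\qquad\text{for all }i>0,\ l,\text{ and }I.
\]
By Beilinson's resolution of the diagonal, $\mathscr G_l$ is therefore an
iterated extension of the objects
\[
\cO(-d-i_1,-i_2,\dots,-i_r)[i_1+\dots+i_r].
\]
By Proposition~\ref{prop:lip}, tensoring with $q^*\mathscr G_l$ lowers phases
by at most
\[
n\cdot\frac{2d}{\pi\cdot2pa_1}+O(1/p)=\frac{2n^4s}{\pi a_1}+O(1/p).
\]
The implied constants do not depend on $l$. By \eqref{eq:s}, the main term is
less than $2/(7\pi)<1/10$. The proposition now follows from \eqref{eq:pieces}.
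\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix $p$ as in Proposition~\ref{prop:estimate}. Since $\sigma_z$ need not be
rational, we first work with nearby rational stability conditions. Let $\cN$ be
an open neighborhood of $\sigma_z$ in $\Stab_{(\Lambda,v)}(\Db(A_0))$ on which
all slicings are within $1/200$ of $\cP_z$. For rational $\tau\in\cN$,
Proposition~\ref{prop:estimate} shows that Theorem~\ref{thm:induce} applies
with $\eta=11/100$. It gives a stability condition $\tau'$ on $\Db(X_0)$, and
Theorem~\ref{thm:lift} then gives a stability condition $\widetilde\tau$ on
$\Db(X)$. Its central charge is $Z_\tau\circ u$, where
$u\colon\Knum(X)\to\Lambda$ is defined by $u(E)=v(\Phi E_0)$. Since
$2\eta+1/200<1/4$, every $\widetilde\tau$-semistable object $E$ of phase $\phi$
has a reduction $E_0$ with
\begin{equation}\label{eq:window}
\Phi E_0\in\cP_z([\phi-1/4,\phi+1/4]).
\end{equation}

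\emph{Existence and the support property.}
Let $c$ be a support constant for $\sigma_z$. The Harder--Narasimhan filtration
of $\Phi E_0$ is the direct sum of those of the $\Phi_\alpha E_0$. So
\eqref{eq:norm} and \eqref{eq:window} give
\[
\|u(E)\|\leq\|E\|\leq\sqrt2\,c\,|Z_z(u(E))|
\]
for all $\widetilde\tau$-semistable $E$, with a constant independent of $\tau$.
After shrinking $\cN$, we may therefore assume that
\[
|Z_{\tau_1}(u(E))-Z_z(u(E))|\leq\tfrac1{100}|Z_z(u(E))|
\]
for all such $E$ and all $\tau_1\in\cN$. In particular, each $\widetilde\tau$
has the support property with respect to $\Knum(X)$.

Fix a rational $\tau_0\in\cN$. By (S3), $\widetilde\tau_0$ deforms to a
continuous family $(\widehat\tau)_{\tau\in\cN}$ of stability conditions with
respect to $\Knum(X)$, with central charges $Z_\tau\circ u$ and with slicings
within $1/10$ of that of $\widetilde\tau_0$. Suppose that $\tau$ is rational.
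Combining \eqref{eq:window} for $\tau_0$ with the bounds on phases in
Theorems~\ref{thm:induce} and~\ref{thm:lift}, we see that the slicings of
$\widetilde\tau$ and $\widetilde\tau_0$ are within $1/4+1/200$ of each other.
So $\widehat\tau=\widetilde\tau$ by (S2).

Let $\sigma$ be the member of this family over $\sigma_z$, with its central
charge divided by $p^n\deg(q)\rk(W)$. By \eqref{eq:charge}, the central charge
of $\sigma$ is $Z_{B,\omega}$. This proves existence and \eqref{main:support}.

\emph{Skyscraper sheaves.}
Let $\tau\in\cN$ be rational, and let $\psi$ be the common $\tau$-phase of the
skyscraper sheaves on $A_0$. For a closed point $x_0\in X_0$, the object
$\Phi\cO_{x_0}$ is a sheaf of finite length, so it is $\tau$-semistable of
phase $\psi$. By Theorem~\ref{thm:induce}\eqref{ind:phases}, $\cO_{x_0}$ is
$\tau'$-semistable of phase $\psi$. Suppose that it is an extension of $E_2$ by
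$E_1$, both semistable of this phase. By
Theorem~\ref{thm:induce}\eqref{ind:JH}, the $\Phi E_i$ are $\tau$-semistable,
and their Jordan--H\"older factors are skyscraper sheaves. So the $\Phi E_i$,
and hence the $E_i$, are sheaves, and one of them vanishes. Thus $\cO_{x_0}$ is
$\tau'$-stable. By Theorem~\ref{thm:lift}, $\cO_x$ is $\widetilde\tau$-stable
of phase $\psi$ for every closed point $x\in X$.

The rational points are dense in $\cN$. By (S4), $\cO_x$ is
$\widehat\tau$-semistable for all $\tau\in\cN$, and its $\sigma$-phase is $1$.
Let $E\subset\cO_x$ be a $\sigma$-stable subobject of phase $1$. It remains
$\widehat\tau$-stable for $\tau$ near $\sigma_z$. If $u(E)$ and $u(\cO_x)$ were
not proportional, then $E$ would have larger phase than $\cO_x$ for some such
$\tau$, which is impossible. So they are proportional, and $E$ and $\cO_x$ are
stable of the same phase for nearby rational $\tau$. Hence $E\cong\cO_x$. This
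proves \eqref{main:points}.

\emph{The inequality.}
By summing over Jordan--H\"older factors, we may assume that $E$ is
$\sigma$-stable. Then it is $\widetilde\tau$-stable for some rational
$\tau\in\cN$, so it has a reduction satisfying \eqref{eq:window}. Now
\eqref{main:ineq} follows from Corollary~\ref{cor:derivatives} and
\eqref{eq:charge}, since $N=nr$.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:curvature}]
We check \eqref{eq:hyp}. If $\omega$ is the class of a K\"ahler form of
curvature at most $c$, then $T_X\langle c\,\omega\rangle$ is Griffiths
semipositive, hence nef. Taking the trace of the upper bound shows that
$K_X+nc\,\omega$ is nef. This settles the first case.

For the second, put $\xi=K_X+(2n+2)H$. The bundle $\Omega_X(2H)$ is globally
generated, and hence so is
$\wedge^{n-1}(\Omega_X(2H))=T_X(K_X+2(n-1)H)$. Thus $T_X\langle\xi\rangle$ is
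nef. Since $K_X+(n+1)H$ is nef, the class $K_X+\xi$ is nef and $\xi$ is ample.
So $\omega$ is ample and satisfies \eqref{eq:hyp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
By the stability theorem of Kodaira and Spencer, a K\"ahler form in the class
$\omega_0$ extends to a smooth family of K\"ahler forms on the nearby fibers.
Let $s$ be close to $0$, and let $\omega\in H^{1,1}(X_s,\R)$ be close to
$\omega_0$. The harmonic representative of $\omega$ is then a K\"ahler form
which is $C^2$-close to the original one. So its curvature is at most a
constant $c$ independent of $s$ and $\omega$. Multiplying a K\"ahler form by
$t$ divides this bound by $t$. By Corollary~\ref{cor:curvature}, we may take
$t_0=\max\{1,8n^5c\}$.
\end{proof}

\end{document}
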